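# Maharam algebras with no random reals, and with perfectly many

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a Borel ccc forcing that adds a new real but adds neither a Cohen real nor a random real. This answers a question of Prikry and a problem of Shelah. We obtain continuum many such forcings, no two of which add a common new real. The same method gives a σ-linked $\omega^\omega$-bounding forcing that adds a perfect set of mutually random reals, answering questions of Brendle and of Brendle and Judah. It also gives the consistency of $\mathfrak d<\operatorname{wcov}(\mathcal N)$ and of $\operatorname{wunif}(\mathcal N)<\mathfrak b$.

## 1. Introduction

Random forcing is the prototype of a ccc forcing that adds reals but no unbounded reals. We show that a forcing with these properties can add no random reals at all, and that it can also add far more than random forcing does.

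### Prikry's problem

Prikry asked whether it is consistent that every nontrivial ccc forcing adds a Cohen real or a random real (see [Ve]). Shelah [Sh2, Problem 4.7] asked for a proof that every Suslin ccc forcing that adds a real does so.

Counterexamples among arbitrary ccc forcings were known under extra hypotheses, such as the existence of a Suslin tree or of a nowhere dense ultrafilter [BS]. In the positive direction, Shelah [Sh1] proved that a Suslin ccc forcing that adds an unbounded real adds a Cohen real. Farah and Zapletal [FZ] and Veličković [Ve] reduced the remaining definable case to Maharam algebras.

Talagrand [Ta] constructed a Maharam algebra that is not a measure algebra. Perović and Veličković [PV] obtained uncountably many non-isomorphic separable examples. These results do not exclude atomless measurable subalgebras, and to my knowledge the questions of Prikry and Shelah have remained open.

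**Theorem A.** *There are atomless Maharam algebras $\mathbb M_\beta$, $0<\beta<1/2$, each the completion of a Borel σ-linked forcing, with the following properties.*

1. *$\mathbb M_\beta$ adds neither a Cohen real nor a random real.*
2. *Let $\beta\ne\gamma$. If $G\subseteq\mathbb M_\beta$ and $H\subseteq\mathbb M_\gamma$ are generic over $V$, not necessarily mutually, then every real in $V[G]\cap V[H]$ lies in $V$.*
3. *If $\beta\neq\gamma$, no atomless complete Boolean algebra embeds completely both into a principal ideal of $\mathbb M_\beta$ and into a principal ideal of $\mathbb M_\gamma$.*

Thus both questions have negative answers in ZFC. Call a family of atomless complete Boolean algebras a *basis* if the completion of every atomless Suslin ccc forcing has, below some condition, a member of the family as a complete subalgebra. By (3), every basis has size at least $2^{\aleph_0}$.

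### Perfect sets of random reals

Let $P^{(k)}$ be the set of $k$-tuples of distinct elements of $P$. A perfect set $P\subseteq2^\omega$ consists of *mutually random reals* over $V$ if, for each $k$, the set $P^{(k)}$ misses every Lebesgue null Borel set coded in $V$.

Cichoń showed that random forcing adds no perfect set of random reals (see [BaJ1]). Bartoszyński and Judah [BaJ1] obtained such a set from a dominating real followed by a random real. Brendle [Br] showed that its elements can be made mutually random. Brendle and Judah [BrJ] added a perfect set of random reals without adding a dominating real. Without a dominating real, the ground model reals must become null [BrJS].

Brendle and Judah asked whether a perfect set of random reals always yields an unbounded real [BrJ, Question 3]. Brendle asked whether a perfect set of mutually random reals yields a dominating real, or at least an unbounded one [Br, Questions 2.7 and 2.9]. All three implications fail.

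For $z=(x_n)_{n\in\omega}\in(2^\omega)^\omega$, let $P_z$ be the closure of $\{x_n:n\in\omega\}$.

**Theorem B.** *There is a nonzero Maharam submeasure $\nu$ on the Borel subsets of $(2^\omega)^\omega$ such that, for every $k\geq1$ and every Lebesgue null $Y\subseteq(2^\omega)^k$, for $\nu$-almost every $z$ the set $P_z$ is perfect and $P_z^{(k)}\cap Y=\emptyset$. The associated forcing is σ-linked and $\omega^\omega$-bounding, and it adds a perfect set of mutually random reals.*

Following [BrJ], $\operatorname{wcov}(\mathcal N)$ is the least number of null sets whose union meets every perfect set. Dually, $\operatorname{wunif}(\mathcal N)$ is the least size of a family of perfect sets such that each null set misses one of them. The next theorem answers both parts of [BrJ, Question 3′].

**Theorem C.** *It is consistent that $\mathfrak d=\aleph_1<\operatorname{wcov}(\mathcal N)=\aleph_2$. In the Laver model, $\operatorname{wunif}(\mathcal N)=\aleph_1<\mathfrak b=\aleph_2$.*

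### Method and credit

Section 2 builds on the solution of Maharam's problem. Thin sets are due to Roberts [Ro]. Requiring their holes to be large for a submeasure, using power-law weights, averaging over intervals, and cutting covers at their medians are ideas of Farah [Fa] and Talagrand [Ta].

There are three new features.

- Thinness is defined in terms of the very submeasure being constructed, by a recursion reminiscent of Tsirelson's norm. This makes the construction short.
- Thinness comes in degrees. This gives Theorem A.
- The algebras in the underlying filtration may be atomless. This gives Theorem B.

Talagrand's theorem is not used.

### Standard facts

A *submeasure* is a finite, monotone, subadditive set function vanishing at $\emptyset$. It is *exhaustive* if it tends to $0$ along every disjoint sequence. A submeasure on a σ-algebra is *Maharam* if it tends to $0$ along every sequence decreasing to $\emptyset$.

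An exhaustive submeasure $\nu$ on the clopen subsets of a Cantor space extends uniquely to a Maharam submeasure on the Borel sets. (Take the metric completion [Fr, §393] and apply the Loomis–Sikorski theorem.) The extension is countably subadditive and continuous under pointwise convergence of sets. Borel sets can be approximated in $\nu$ by clopen sets, by closed subsets and by open supersets.

For $\nu\ne0$, the *Maharam algebra* $\mathbb M_\nu=\mathrm{Borel}/\mathrm{Null}(\nu)$ is complete, ccc and weakly distributive. Hence it is $\omega^\omega$-bounding and adds no Cohen reals. It is σ-linked, as witnessed by the families $\{B:\nu(B\triangle C)<\nu(C)/2\}$ for clopen $C$. The closed $\nu$-positive sets form a dense subset on which order and incompatibility are Borel.

The forcing adds a generic point $z$ that avoids all ground model $\nu$-null Borel sets. Every real in the extension is $f(z)$ for a ground model Borel function $f$. We write $\lambda$ for Lebesgue measure.

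## 2. A construction of exhaustive submeasures

Let $(\Omega,\mu)$ be a probability space. Let $\mathcal B_0\subseteq\mathcal B_1\subseteq\cdots$ be algebras of measurable sets with union $\mathcal B$, and let $\mathcal D_n\subseteq\mathcal B_{n+1}$. Assume:

**(H)** For all $n,k\in\omega$ and $a>0$ there is $a'>0$ with the following property. Removing at most $k$ members of $\mathcal D_n$ from a set $A\in\mathcal B_n$ with $\mu(A)\ge a$ leaves a set of measure at least $a'$.

Fix $0<\beta\le1/2$, and put $\theta=1/1000$ and $\varepsilon_n=\theta2^{-n}$. Let $a_0=1$. Given $a_n$, apply (H) with $a=a_n^2/8$ and $k=1/\varepsilon_n$, and put
$$a_{n+1}=\min\{a_n/2,\ a'/(k+1)\}.$$
A set is *$n$-large* if it belongs to $\mathcal B_n$ and has measure at least $a_n$.

### Tests

A *test* will have a *body* in $\mathcal B$, a positive *weight*, and finitely many disjoint nonempty intervals of integers. It is *inside* $I$ if all its intervals are contained in $I$. Families of tests are finite, with repetitions allowed. For a family $F$, let $w(F)$ be its total weight and $[F]$ the union of its bodies.

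A *simple test of level $n$* has the single interval $[n,n+1)$ and weight $\varepsilon_n$. Its body is either a member of $\mathcal D_n$ or a member of $\mathcal B_{n+1}$ that is not $(n+1)$-large. The choice of $a_{n+1}$ gives:

**(S)** If $A\in\mathcal B_n$, $\mu(A)\ge a_n^2/8$, and $F$ consists of simple tests of level $n$ with $w(F)\le1$, then $A\setminus[F]$ is $(n+1)$-large.

We define thin sets and compound tests simultaneously. Let $0<\delta\le1$.

- A set $X\in\mathcal B_n$ is *$\delta$-thin on $[m,n)$* if $A\setminus(X\cup[F])$ is $n$-large whenever $A$ is $m$-large and $F$ is a family of tests inside $[m,n)$ with $w(F)\le\delta\theta$.
- A *compound test* consists of a number $\delta$ and *pieces* $(I_1,X_1),\dots,(I_N,X_N)$, where $N\geq1$, $I_1<\dots<I_N$, and $X_j$ is $\delta$-thin on $I_j$. Its body is $\bigcap_jX_j$ and its weight is $(N\delta)^{-\beta}$.

A compound test of weight $w<1$ satisfies
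$$N\ge N\delta=w^{-1/\beta}\ge w^{-2}>1. \tag{1}$$
So the compound tests occurring in the definition of thinness on $I$ have only intervals shorter than $I$. The definition is therefore a legitimate recursion on $|I|$.

We may *restrict* a compound test to a fraction $p>0$ of its pieces. This can only enlarge its body, and it multiplies the weight by $p^{-\beta}\le p^{-1/2}$.

For $E\in\mathcal B$ put
$$\nu^m(E)=\inf\bigl(\{1\}\cup\{w(F):F\text{ is inside }[m,\infty),\ E\subseteq[F]\}\bigr),\qquad \nu=\nu^0.$$
These are submeasures, and $\nu\le\nu^m$.

### The lower bound

**Lemma 1.** *Let $F$ be a family of tests inside $[m,n)$ and let $A\in\mathcal B_m$. Then $A\setminus[F]$ is $n$-large in each of the following cases:*

*(a) $m\le n$, $A$ is $m$-large, and $w(F)\le10\theta$;*

*(b) $m<n$, $\mu(A)\ge a_m^2/8$, and $w(F)\le5\theta$.*

*Proof.* (a) We describe a reduction step for a family of total weight $W\le1/100$ that contains a compound test.

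Take a compound test of greatest weight $w$, with parameter $\delta$ and pieces $(I_j,X_j)$, $1\le j\le N$. For each other test $u$, let $p_j(u)$ be the fraction of its intervals contained in $I_j$. Since $\sum_jp_j(u)\le1$, by (1) we can choose $j$ with
$$\sum_up_j(u)w(u)\le W/N\le W\delta w^2.$$

Call $u$ *captured* if $p_j(u)\ge w$. Restrict each captured test to its intervals contained in $I_j$; captured simple tests are unchanged. The resulting family $F'$ is inside $I_j$, and
$$w(F')\le w^{-3/2}\sum_up_j(u)w(u)\le\delta Ww^{1/2}\le\delta\theta.$$
Record the triple $(I_j,X_j,F')$. Remove the chosen test and the captured tests from the family. Their bodies are contained in $X_j\cup[F']$.

The remaining simple tests have levels outside $I_j$. From each remaining compound test, delete the pieces whose intervals meet $I_j$. Such a test has at least $w^{-2}$ intervals, and at most two of them meet $I_j$ without being contained in it. So the fraction deleted is at most $w+2w^2\le2w$. The new total weight is at most
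$$(W-w)(1-2w)^{-1/2}\le(W-w)(1+2w)\le W.$$

Repeat this step until only simple tests remain. The recorded intervals are pairwise disjoint and contain none of the levels of the remaining tests.

Now go from $m$ to $n$, starting with $A$. At a recorded interval $I_j$, remove $X_j\cup[F']$. By thinness, the result is large at the right endpoint of $I_j$. At every other level, remove the simple tests of that level and apply (S). We end with an $n$-large subset of $A\setminus[F]\in\mathcal B_n$.

(b) Remove from $A$ the bodies of the simple tests of level $m$. By (S), the result is $(m+1)$-large. From each compound test delete the piece, if any, whose interval contains $m$. This at most doubles the weight. Now apply (a) on $[m+1,n)$. ∎

In particular,
$$\nu^m(A)\ge10\theta\quad\text{for every $m$-large }A. \tag{2}$$

### Exhaustivity

The *centre* of a compound test with $N\ge2$ pieces is the integer $c$ for which $I_{\lceil N/2\rceil}=[b,c)$. Its *lower half* consists of the first $\lceil N/2\rceil$ pieces, and its *upper half* consists of the others. A simple test of level $j$ has centre $j+1$, and both of its halves are the test itself.

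Taking a half at most doubles the weight. If the centre is at most $q$, the lower half is inside $[0,q)$. If the centre exceeds $q$, the upper half is inside $[q,\infty)$.

**Lemma 2.** *Let $(E_i)$ be a disjoint sequence in $\mathcal B$, let $m\in\omega$, and let $\eta>0$. There is $n>m$ such that, for every sufficiently large $i$, some set $X$ is $1$-thin on $[m,n)$ and satisfies $\nu(E_i\setminus X)\le\eta$.*

*Proof.* Put $G_r=E_0\cup\dots\cup E_r$. Let $\mathcal C_r$ consist of those $A\in\mathcal B_m$ for which $A\cap G_r$ is covered by a family inside $[m,\infty)$ of weight at most $2\theta$. The classes $\mathcal C_r$ decrease with $r$ and are closed under subsets in $\mathcal B_m$.

*Step 1: almost maximal unions.* Define
$$s(r,l)=\sup\{\mu(A_1\cup\dots\cup A_l):A_j\in\mathcal C_r\},\qquad s(l)=\lim_rs(r,l),$$
with $s(0)=0$. Put $\kappa=a_m/4$. Since $s\le1$, there is $l\le1/\kappa$ with $s(l+1)<s(l)+\kappa$. Choose $r_0$ with $s(r_0,l+1)<s(l)+\kappa$.

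For each $r\ge r_0$, choose disjoint $A^r_1,\dots,A^r_l\in\mathcal C_r$ whose union $A^r$ has measure greater than $s(l)-\kappa$. Then
$$\mu(B\setminus A^r)<a_m/2\quad\text{for all }B\in\mathcal C_{r_0}. \tag{3}$$
Let $F_j^r$ be a family witnessing $A_j^r\in\mathcal C_r$.

*Step 2: choice of $n$ and $X$.* Let $W_r(q)$ be the total weight of the tests in $F^r_1,\dots,F^r_l$ with centre at most $q$. These functions are nondecreasing and bounded by $2l\theta$. So along some infinite set $R$ of indices $r$ they converge pointwise to a bounded nondecreasing function $W$. Choose $n>m$ such that $G_{r_0}\in\mathcal B_n$ and $W(q)-W(n)<\eta/4$ for all $q\ge n$.

Fix $i>r_0$. Choose $q>n$ with $E_i\in\mathcal B_q$ and $l\varepsilon_{q-1}\le\eta/2$. Then choose $r\in R$ with $r\ge i$ and $W_r(q)-W_r(n)<\eta/4$. From $F_j^r$ form three families:

- $\mathrm{Low}_j$, the lower halves of the tests with centre at most $n$;
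- $\mathrm{Mid}_j$, the lower halves of the tests with centre in $(n,q]$;
- $\mathrm{High}_j$, the upper halves of the tests with centre greater than $q$.

They are inside $[m,n)$, $[m,q)$ and $[q,\infty)$ respectively. Each has weight at most $4\theta$, and $\sum_jw(\mathrm{Mid}_j)\le\eta/2$. Set
$$X=\bigl(\Omega\setminus(A^r\cup G_{r_0})\bigr)\ \cup\ \bigcup_{j=1}^l\bigl(A_j^r\cap[\mathrm{Low}_j]\bigr)\in\mathcal B_n.$$

*Step 3: $E_i\setminus X$ is small.* The set
$$Z_j=(E_i\cap A_j^r)\setminus([\mathrm{Low}_j]\cup[\mathrm{Mid}_j])$$
belongs to $\mathcal B_q$ and is covered by $\mathrm{High}_j$. By (2) it is not $q$-large, so it is the body of a simple test of level $q-1$. Since $E_i\cap G_{r_0}=\emptyset$, we have
$$E_i\setminus X\subseteq\bigcup_j([\mathrm{Mid}_j]\cup Z_j).$$
Thus $\nu(E_i\setminus X)\le\eta/2+l\varepsilon_{q-1}\le\eta$.

*Step 4: $X$ is thin.* Let $A$ be $m$-large, and let $F$ be inside $[m,n)$ with $w(F)\le\theta$. It suffices to find an $n$-large subset of $A\setminus(X\cup[F])$.

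Suppose first that $B=A\setminus A^r$ has measure at least $a_m/2$. By (3), $B\notin\mathcal C_{r_0}$. The set $(B\cap G_{r_0})\setminus[F]\in\mathcal B_n$ is disjoint from $X$. If it were not $n$-large, adding it to $F$ as a simple test of level $n-1$ would witness $B\in\mathcal C_{r_0}$. So it is $n$-large.

Otherwise $\mu(A\cap A^r)>a_m/2$, and some $j$ satisfies $\mu(A\cap A_j^r)\ge a_m/(2l)\ge a_m^2/8$. By Lemma 1(b), the set $(A\cap A_j^r)\setminus([\mathrm{Low}_j]\cup[F])$ is $n$-large. It too is disjoint from $X$. ∎

**Theorem 3.** *The submeasure $\nu$ is nonzero and exhaustive. Moreover, $\nu(D)\le2^{-n}$ if $D\in\mathcal D_n$, or if $D\in\mathcal B_{n+1}$ and $\mu(D)<a_{n+1}$.*

*Proof.* By (2) and the definition of simple tests, only exhaustivity remains. Let $(E_i)$ be disjoint and fix $N$. Apply Lemma 2 $N$ times in succession, with $\eta=N^{-2}$, to obtain consecutive intervals $I_1<\dots<I_N$. For all large $i$ there are sets $X_j$, $1$-thin on $I_j$, with $\nu(E_i\setminus X_j)\le N^{-2}$. These form a compound test, so $\nu(E_i)\le N^{-\beta}+N^{-1}$. ∎

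## 3. No random reals: proof of Theorem A

Let $\Omega=2^\omega$ with Lebesgue measure. Let $\mathcal B_n$ be the algebra generated by the first $n$ coordinates, and let $\mathcal D_n=\emptyset$. Then (H) is trivial. Since $a_n\le2^{-n}$, the $n$-large sets are exactly the nonempty members of $\mathcal B_n$. All simple tests have empty bodies, and we discard them.

For $0<\beta\le1/2$, write $\nu_\beta$ and $\nu_\beta^m$ for the resulting submeasures, and let $\mathbb M_\beta=\mathbb M_{\nu_\beta}$. We need three observations.

**Points are null.** A set $\{z:z(i)=e\}$ is $1$-thin on $[i,i+1)$. Hence every atom of $\mathcal B_n$ has submeasure at most $n^{-\beta}$. So points are null, the generic point is a new real, and $\mathbb M_\beta$ is atomless.

**The $\nu^m_\beta$ all have the same null sets.** By (1), in a family of weight less than $1/(2m+2)$ every test has more than $2m$ pieces. Deleting those that meet $[0,m)$ at most doubles the weight. Thus $\nu_\beta^m(E)\le2\nu_\beta(E)$ whenever $\nu_\beta(E)<1/(2m+2)$. It follows that $\nu_\beta^m$ is exhaustive. Its Borel extension dominates $\nu_\beta$ and has the same null sets.

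**A criterion for thinness.** Directly from the definitions, for $m<n$:

**(T)** If $H\in\mathcal B_n$ and $\nu_\beta^m(A\cap H)>\theta$ for every atom $A$ of $\mathcal B_m$, then $\Omega\setminus H$ is $1$-thin on $[m,n)$ for the exponent $\beta$.

**Lemma 4.** *Let $J_1<\dots<J_L$ be intervals partitioning an interval $I$, and let $X_j$ be $1$-thin on $J_j$. Then $\bigcup_jX_j$ is $(2L)^{-\beta}$-thin on $I$.*

*Proof.* Let $F$ be inside $I$ with $w(F)\le(2L)^{-\beta}\theta$. By (1), a test in $F$ has $N\ge2L$ intervals. At most $L-1$ of these fail to lie in a single $J_j$, so some $J_j$ contains at least $N/(2L)$ of them. Restrict the test to those pieces.

Doing this for every test gives families $F_j$ inside $J_j$ that together cover $[F]$ and have total weight at most $\theta$. Starting from a set that is large at the left endpoint of $I$, remove $X_j\cup[F_j]$ for $j=1,\dots,L$ in turn. Thinness preserves largeness at each step. ∎

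The next lemma uses the argument of Hobby and Rice [HR], which does not need additivity.

**Lemma 5.** *Let $\varphi_1,\dots,\varphi_d$ be Maharam submeasures on the Borel subsets of $[0,1]$ that vanish on points. There is a Borel set $C$ such that, for every $i$, both $C$ and its complement have $\varphi_i$-submeasure at least $\varphi_i([0,1])/2$.*

*Proof.* For $y\in\mathbb R^{d+1}$ with $\sum_j|y_j|=1$, cut $[0,1]$ into consecutive intervals of lengths $|y_j|$. Let $C(y)$ be the union of those with $y_j>0$. If $y^t\to y$, then $C(y^t)\to C(y)$ pointwise outside a finite set. So $y\mapsto(\varphi_i(C(y)))_{i\le d}$ is continuous.

By the Borsuk–Ulam theorem, this map takes the same value at some pair $y,-y$. The sets $C(y)$ and $C(-y)$ are complementary up to a finite set. Apply subadditivity. ∎

Call a Borel function $f:\Omega\to[0,1]$ *$\beta$-diffuse* if all its fibres are $\nu_\beta$-null.

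**Proposition 6.** *Let $0<\beta<\gamma\le1/2$, let $f$ be $\beta$-diffuse, and let $g$ be $\gamma$-diffuse. There is a Borel set $C\subseteq[0,1]$ with*
$$\nu_\beta(\{f\notin C\})=\nu_\gamma(\{g\in C\})=\lambda(C)=0.$$

*Proof.* It suffices to make all three quantities arbitrarily small. Indeed, if they are at most $2^{-t}$ for $C^t$, then $\limsup_tC^t$ works.

Fix a large $L$, put $K=\lceil L^{(\beta+\gamma)/2}\rceil$, and let $0<\eta\le\theta$. Divide $\{0,\dots,KL-1\}$ into $K$ consecutive blocks of length $L$. We choose integers $0=m_0<m_1<\dots<m_{KL}$ and sets $C_i,H_i,H_i'$ by recursion.

Given $m=m_i$, apply Lemma 5 to the finitely many submeasures
$$B\mapsto\nu_\beta^m(A\cap f^{-1}B),\qquad B\mapsto\nu_\gamma^m(A\cap g^{-1}B),$$
where $A$ ranges over the atoms of $\mathcal B_m$. They vanish on points, and by (2) their total values are at least $10\theta$. We obtain $C_i$ such that each of them gives both $C_i$ and its complement value at least $5\theta$.

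Replacing $C_i$ by its complement if necessary, we arrange that intersecting with $C_i$ at least halves the Lebesgue measure of the intersection of the earlier sets $C_j$ in its block.

Choose clopen sets $H_i,H_i'$ with
$$\nu_\beta^m(H_i\triangle f^{-1}C_i)<\eta,\qquad\nu_\gamma^m(H_i'\triangle g^{-1}C_i)<\eta.$$
Then choose $m_{i+1}>m$ with $H_i,H_i'\in\mathcal B_{m_{i+1}}$. By (T), on the interval $[m_i,m_{i+1})$ the set $\Omega\setminus H_i$ is $1$-thin for $\beta$, and $H_i'$ is $1$-thin for $\gamma$.

With $b$ ranging over the blocks, put
$$C=\bigcup_b\bigcap_{i\in b}C_i.$$
Then $\lambda(C)\le K2^{-L}$.

By Lemma 4, $\bigcap_b\bigcup_{i\in b}(\Omega\setminus H_i)$ is the body of a test for $\beta$ with $K$ pieces and $\delta=(2L)^{-\beta}$. Hence
$$\nu_\beta(\{f\notin C\})\le\bigl(K(2L)^{-\beta}\bigr)^{-\beta}+KL\eta.$$
Each $\bigcap_{i\in b}H_i'$ is the body of a test for $\gamma$ with $L$ pieces and $\delta=1$. Hence
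$$\nu_\gamma(\{g\in C\})\le KL^{-\gamma}+KL\eta.$$
Since $\beta<(\beta+\gamma)/2<\gamma$, all three bounds become arbitrarily small if we first take $L$ large and then $\eta$ small. ∎

*Proof of Theorem A.* The map $e(z)=\sum_iz(i)2^{-i-1}$ is diffuse for every exponent. Every new element of $[0,1]$ in an $\mathbb M_\beta$-extension has the form $f(z)$ for a $\beta$-diffuse $f\in V$. To see this, take any Borel $f\in V$ representing it. Only countably many fibres of $f$ are non-null, and $z$ lies in none of them. Replace $f$ by $e$ on their union.

Apply Proposition 6 with $\gamma=1/2$ and $g=e$. It shows that every new real in the extension lies in a ground model Lebesgue null set. So there are no random reals. There are no Cohen reals either, since the forcing is $\omega^\omega$-bounding. This proves (1).

For (2), assume $\beta<\gamma$. A common new real would equal both $f(z_G)$ and $g(z_H)$, with $f$ and $g$ diffuse. It would then lie both inside and outside the set $C$ of Proposition 6.

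For (3), suppose $Q$ embeds in both principal ideals. As a subspace of the separable metric space $\mathbb M_\beta$, it has a countable metrically dense subset, which completely generates it. Since $Q$ is atomless, the trace of the generic filter on this subset is a new real. Let $\dot r$ name a code for it in $[0,1]$. Represent the two images of $\dot r$ by diffuse functions and apply Proposition 6. Complete embeddings preserve the Boolean value of "$\dot r\in C$", so this value is both $1$ and $0$, a contradiction. ∎

## 4. Perfectly many random reals: proof of Theorem B

The idea is to add the points $x_n$ one at a time, each being almost indistinguishable from an earlier point.

Let $\Omega=(2^\omega)^\omega$ with the product measure $\mu$. Let $\mathcal B_n$ consist of the Borel sets depending only on $x_0,\dots,x_{n-1}$. Fix $\pi:\omega\setminus\{0\}\to\omega$ such that $\pi(n)<n$ and every value is taken infinitely often.

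For $z=(x_i)_i$ and $n\ge1$, let $z^{[n]}$ be $(x_0,\dots,x_{n-1})$ with the entry $x_{\pi(n)}$ replaced by $x_n$. For Borel $E\subseteq(2^\omega)^n$ put
$$D_n(E)=\{z:\text{exactly one of }z{\restriction}n,\ z^{[n]}\text{ lies in }E\}.$$
Let $\mathcal D_n$ be the family of these sets, and let $\mathcal D_0=\emptyset$.

**Verification of (H).** Regard $A\in\mathcal B_n$ as a subset of $(2^\omega)^n$. Sets $E_1,\dots,E_k$ divide it into at most $2^k$ cells $A_j$. Let $y$ denote the coordinates below $n$ other than $\pi(n)$, and let $p_j(y)$ be the measure of the section of $A_j$ at $y$. By Cauchy–Schwarz, the probability that $z{\restriction}n$ and $z^{[n]}$ lie in the same cell is
$$\int\sum_jp_j(y)^2\,dy\ \ge\ 2^{-k}\int\Bigl(\sum_jp_j(y)\Bigr)^2dy\ \ge\ 2^{-k}\mu(A)^2.$$
This event is contained in $A\setminus\bigcup_iD_n(E_i)$, so (H) holds.

Take the submeasure of Theorem 3 with $\beta=1/2$. Restrict it to the clopen sets, and let $\nu$ be the Borel extension of this restriction. By continuity:

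**(P1)** $\nu(D_n(E))\le2^{-n}$ for every open $E\subseteq(2^\omega)^n$.

**(P2)** $\nu(Z)\le2^{-n}$ for every open $Z\in\mathcal B_{n+1}$ with $\mu(Z)<a_{n+1}$.

The rest of the proof uses only that $\nu$ is a nonzero Maharam submeasure satisfying (P1) and (P2).

**$P_z$ is perfect.** Apply (P1) to each of the first $n$ digits of $x_{\pi(n)}$. Since $\sum_n n2^{-n}<\infty$, almost every $z$ satisfies
$$x_n{\restriction}n=x_{\pi(n)}{\restriction}n\quad\text{for all sufficiently large }n. \tag{4}$$
By (P2), for almost every $z$ the $x_n$ are pairwise distinct. For such $z$ no $x_i$ is isolated, so $P_z$ is perfect.

**$P_z^{(k)}$ avoids a given null set $Y$.** For each $m\ge k$, choose an open set $U_m\supseteq Y$ of measure less than $a_{m+1}/m^k$. For a tuple $\bar\imath=(i_1,\dots,i_k)$, write $x_{\bar\imath}=(x_{i_1},\dots,x_{i_k})$. Let $B_m$ be the union of the following sets:

- the set of $z$ such that $x_{\bar\imath}\in U_m$ for some tuple $\bar\imath$ of distinct indices below $m$;
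- the sets $D_n(\{y:y_{\bar\imath}\in U_m\})$, for $n\ge m$ and $\bar\imath$ a tuple of distinct indices below $n$.

Then
$$\nu(B_m)\le2^{-m}+\sum_{n\ge m}n^k2^{-n}.$$
This is summable in $m$, so almost every $z$ belongs to only finitely many $B_m$.

The *$m$-root* of $n$ is the first of $n,\pi(n),\pi(\pi(n)),\dots$ that is less than $m$.

*Claim. If $z\notin B_m$ and the entries of $\bar\imath$ have distinct $m$-roots, then $x_{\bar\imath}\notin U_m$.*

Induct on the largest entry $n$. If $n<m$, the claim holds by the definition of $B_m$. Otherwise replace $n$ by $\pi(n)$, obtaining $\bar\jmath$. Its entries are below $n$ and still have distinct roots, so $x_{\bar\jmath}\notin U_m$. Since $z\notin D_n(\{y:y_{\bar\jmath}\in U_m\})$, also $x_{\bar\imath}\notin U_m$. This proves the claim.

Now suppose $z$ satisfies (4) and belongs to only finitely many $B_m$. Let $y_1,\dots,y_k\in P_z$ be distinct. Choose $m$ so large that $z\notin B_m$, the equality in (4) holds for all $n\ge m$, and the strings $y_j{\restriction}m$ are distinct.

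Each $x_n$ has the same first $m$ digits as the point indexed by its $m$-root. So points $x_n$ sufficiently close to different $y_j$ have different $m$-roots. By the claim, $(y_1,\dots,y_k)$ is a limit of tuples outside the open set $U_m$. It therefore lies outside $Y$.

The exceptional $\nu$-null sets above are Borel, and the deduction for a point $z$ outside them is valid in every outer model. Hence, for an $\mathbb M_\nu$-generic $z$, the set $P_z$ is a perfect set of mutually random reals over $V$. ∎

## 5. The cardinal invariants: proof of Theorem C

For the first assertion, start with CH. Iterate the algebra of Theorem B, constructed anew at each stage, $\omega_2$ times with countable support. The iteration is proper, $\aleph_2$-cc and $\omega^\omega$-bounding [Go], so it forces $\mathfrak d=\aleph_1$ and $\mathfrak c=\aleph_2$. Any $\aleph_1$ Borel null sets are coded in an intermediate model, and the next stage adds a perfect set missing all of them. Thus $\operatorname{wcov}(\mathcal N)=\aleph_2$.

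For the second assertion we use the following proposition. For Lebesgue measure it is due to Woodin and to Judah and Shelah [JS]; see [KS] for related preservation theorems.

**Proposition 7.** *Let $\nu\in V$ be a nonzero Maharam submeasure on the Borel subsets of a Cantor space $\Omega$. After any countable support iteration of Laver forcing, $\Omega\cap V$ is not $\nu$-null.*

Here $\nu$ is interpreted in extensions through its values on clopen sets. It remains Maharam, because exhaustivity on the clopen algebra is a $\mathbf\Pi^1_1$ property.

*Proof.* Let $\mathbf C$ be the space of sequences $f$ of clopen sets with $\nu(f(i))\le2^{-i}$. Write $f\sqsubseteq_nz$ if $z\notin f(i)$ for all $i\ge n$. This is a closed condition on $f$.

The sets $\limsup_if(i)$, for $f\in\mathbf C$, form a base of the $\nu$-null ideal. Indeed, cover a null set by open sets $O_j$ with $\nu(O_j)\le4^{-j}$. By continuity, write $O_j=\bigcup_{i\ge j}C_{j,i}$ with $C_{j,i}$ clopen and $\nu(C_{j,i})\le4^{-i}$. Then put $f(i)=\bigcup_{j\le i}C_{j,i}$.

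Call $z$ *generic over $M$* if it avoids all $\nu$-null Borel sets coded in $M$. Apply Shelah's preservation theorem ([Go, §5], [BaJ2, §6.1]) to the relations $\sqsubseteq_n$. It says that the following property of proper forcings is preserved by countable support iterations.

**(∗)** Let $M\prec H(\chi)$ be countable and contain the forcing and $\nu$, and let $z$ be generic over $M$. Let $\dot f_1,\dots,\dot f_k\in M$ be names for members of $\mathbf C$. Let $(p_j)_j\in M$ be a decreasing sequence of conditions and let $f_1,\dots,f_k\in\mathbf C$ satisfy $p_j\Vdash\dot f_i{\restriction}j=f_i{\restriction}j$. Then some $M$-generic $q\le p_0$ forces that $z$ is generic over $M[G]$ and that $f_i\sqsubseteq_nz$ implies $\dot f_i\sqsubseteq_nz$, for all $i,n$.

Property (∗) implies that $\Omega\cap V$ stays non-null: take $M$ containing a given condition and a given name for a null set, and take $z\in V$ generic over $M$. So it suffices to prove (∗) for Laver forcing. Fix $M$ and $z$.

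Write $S\le_0T$ if $S\subseteq T$ are Laver trees with the same stem. Let $T[t]$ be the subtree of nodes comparable with $t$. We use two standard facts [La].

- Every sentence is decided by some $S\le_0T$.
- For every dense open $D$ there is $S\le_0T$ such that each branch of $S$ passes through a node $t$ with $S[t]\in D$. We say that $S$ *handles* $D$. This is a well-foundedness statement, so it persists to extensions.

*Limits.* Let $\dot K$ name a closed subset of $\Omega$. Say that $T$ *has limit $\rho$ for $\dot K$* if, for every clopen $C$ and every $\eta>0$, all but finitely many immediate successors $t$ of the stem satisfy
$$T[t]\Vdash|\nu(\dot K\cap C)-\rho(C)|<\eta.$$
Then $\rho$ is a submeasure with $\rho\le\nu$, so it extends to the Borel sets. Limits persist under $\le_0$.

Given $T$ and countably many names, some $S\le_0T$ has limits for all of them. To obtain it, enumerate the quantities $\nu(\dot K\cap C)$. Shrink the tree above the $j$-th successor to decide the first $j$ of them to within $1/j$. Then pass to a subsequence of the successors along which all these values converge.

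*Typical points.* For a submeasure $\rho\le\nu$ in $M$, call $z$ *$\rho$-typical* if it avoids all $\rho$-null Borel sets coded in $M$.

**(†)** Suppose that $(\rho_j)_j\in M$, that $\rho_j\le\nu$, and that $\rho_j\to\rho$ on clopen sets. If $z$ is $\rho$-typical, then it is $\rho_j$-typical for infinitely many $j$.

The convergence extends to Borel sets by clopen approximation in $\nu$. In $M$, use the ccc to choose $\rho_j$-null Borel sets $Z_j$ that are maximal modulo $\nu$-null sets. Since $z$ is generic over $M$, it is $\rho_j$-typical exactly when $z\notin Z_j$. Each set $\bigcap_{j\ge n}Z_j$ is $\rho$-null, so it does not contain $z$. This proves (†).

Call $(T,\dot K)\in M$ *good* if $T$ has a limit $\rho$ for $\dot K$ and $z$ is $\rho$-typical.

*One step.* Let $(T,\dot K)$ be good, with limit $\rho$. Let $D\in M$ be dense open, and let $\dot Z\in M$ name a $\nu$-null Borel set. In $M$, choose names $\dot K_j$ for closed subsets of $\dot K\setminus\dot Z$ with $\nu(\dot K\setminus\dot K_j)<2^{-j}$. Still in $M$, choose $S\le_0T$ such that:

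- $S$ handles $D$;
- $S$ has a limit $\rho_j$ for each $\dot K_j$;
- for each immediate successor $t$ of the stem, $S[t]$ has a limit $\rho_{j,t}$ for each $\dot K_j$.

Then $\rho_j\to\rho$, and for fixed $j$ we have $\rho_{j,t}\to\rho_j$ as $t$ runs through the successors. Applying (†) twice gives $j$ such that $(S[t],\dot K_j)$ is good for infinitely many $t$.

*Fusion.* Start with a good pair $(T,\dot K)$. Enumerate the dense open sets in $M$ as $D_n$, and the names in $M$ for $\nu$-null Borel sets as $\dot Z_n$. Repeat the step above, using $D_n$ and $\dot Z_n$ at the nodes $n$ levels above the stem, and keeping only the good successors.

This gives a Laver tree $R\le_0T$ and, for each $t\in R$ extending the stem, a good pair $(T_t,\dot K_t)$, where $T_t$ has stem $t$ and $R[t]\subseteq T_t$. Both the trees and the closed sets decrease along branches.

Let $G\ni R$ be generic, with Laver real $\ell$. The trees $T_t$, $t\subset\ell$, belong to $G\cap M$, and every $D_n$ contains one of them. So $R$ is $M$-generic.

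Moreover, $z\in\dot K_t[G]$ for each such $t$. Otherwise some clopen $C\ni z$ misses $\dot K_t[G]$, and this is forced by some $T_u$ with $t\subseteq u\subset\ell$. The limit of $T_u$ for $\dot K_u$ then vanishes on $C$, contradicting goodness.

Thus $R$ forces that $z\in\dot K$ and that $z$ avoids every $\dot Z_n$. In particular, it forces that $z$ is generic over $M[G]$.

*Conclusion.* Given the data in (∗), let $\dot K^j$ name the complement of $\bigcup_{i\le k}\bigcup_{n\ge j}\dot f_i(n)$. This union has submeasure at most $k2^{1-j}$. In $M$, choose $T^j\le_0p_j$ with a limit $\rho^j$ for $\dot K^j$. Then $\rho^j\to\nu$, so by (†) some $(T^j,\dot K^j)$ is good.

The resulting tree $R$ forces $z\notin\dot f_i(n)$ for $n\ge j$. It also forces $\dot f_i(n)=f_i(n)$ for $n<j$. So $R$ witnesses (∗). ∎

Now take $\nu$ from Section 4, constructed in a ground model of CH, and pass to the Laver model. Properties (P1) and (P2) still hold there, since they follow from their clopen instances. So for each Lebesgue null $Y\subseteq2^\omega$ in the extension, $P_z$ is perfect and misses $Y$ for $\nu$-almost every $z$. By Proposition 7, some such $z$ lies in $V$. The $\aleph_1$ many perfect sets $P_z$ with $z\in V$ therefore witness $\operatorname{wunif}(\mathcal N)=\aleph_1$, while $\mathfrak b=\aleph_2$. This proves Theorem C. ∎
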